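\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bS}{\mathbf S}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bp}{\boldsymbol\varphi}
\DeclareMathOperator{\dv}{div}

\title[The flux problem with Navier slip]{Leray's flux problem for the stationary Navier--Stokes equations with Navier slip\\ in three and higher dimensions}
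\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the stationary Navier--Stokes equations with prescribed normal velocity and Navier's slip condition in every smooth bounded domain of \(\R^d\), \(d\ge2\). The total flux must vanish, but no symmetry, smallness, or condition on the individual fluxes is imposed. The friction coefficient is assumed nonnegative and at least twice the largest principal curvature of the boundary; the factor two is optimal for a priori bounds. For \(d\ge3\) we also solve the exterior problem with arbitrary net flux and fluid at rest at infinity. The proof tests the Bernoulli equation against a positive adjoint weight whose bounds depend on the velocity only through its normal trace, and uses a rotational power-law approximation that preserves the resulting identity.
\end{abstract}

\maketitle
\tableofcontents

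\section{Introduction}\label{sec:intro}

Let \(D\subset\R^d\) (\(d\ge2\)) be a domain with compact smooth boundary \(\Gamma\) and outer unit normal \(\bn\). We study the stationary Navier--Stokes system
\begin{equation}\label{eq:NS}
 -\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p=\ff,\qquad \dv\bu=0\qquad\text{in }D,
\end{equation}
when fluid is injected and withdrawn through \(\Gamma\) and obeys Navier's friction law there:
\begin{equation}\label{eq:BC}
 \bu\cdot\bn=a,\qquad 2(\bE_{\bu}\bn)_\tau+\alpha\bu_\tau=\bg\qquad\text{on }\Gamma.
\end{equation}
Here \(\bE_{\bu}\) is the symmetric part of \(\nabla\bu\), the subscript \(\tau\) denotes the tangential part, and \(\alpha\) is the friction coefficient. If \(D\) is bounded and \(\Gamma_1,\dots,\Gamma_m\) are the components of \(\Gamma\), incompressibility requires
\begin{equation}\label{eq:flux}
 \sum_{j=1}^mF_j=0,\qquad F_j:=\int_{\Gamma_j}a.
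\end{equation}
The flux problem asks whether this one necessary condition guarantees a solution for data of any size.

The question goes back to Leray \cite{Leray}, who prescribed the full velocity on \(\Gamma\) and proved existence when every \(F_j\) vanishes. Hopf's construction \cite{Hopf} of an extension with small convective term needs the same hypothesis \cite{Takeshita}. Existence is also known for small fluxes (see \cite{Galdi}) and for symmetric plane flows \cite{Amick}. Korobkov, Pileckas, and Russo \cite{KPR} solved the problem for all plane domains and for axisymmetric flows, and treated axisymmetric exterior flows in \cite{KPRext}; see \cite{Zhang} for a recent extension to rough data. Their argument is by contradiction and follows level curves of the Bernoulli function of a limiting Euler flow. The general three-dimensional case is open.

For the slip condition \eqref{eq:BC}, the linear theory and the impermeable case \(a=0\) are well developed \cite{SS,AR,AACG}. When \(a\ne0\), Russo and Tartaglione \cite{RT} proved existence in bounded and exterior domains under a smallness assumption on \(a\). For large plane flows, Mucha \cite{Mucha} used the maximum principle for the scalar vorticity. The closest result to ours is due to Galdi and Yamamoto \cite{GY}, who adapted the method of \cite{KPR} and allowed arbitrary fluxes in plane domains, provided the friction is large compared with the curvature. Their proof uses the fact that the Bernoulli function of a plane Euler flow tangent to \(\Gamma\) is constant on each \(\Gamma_j\). Neither tool is available in three dimensions, where, to our knowledge, the problem with large \(a\) has remained open.

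Let \(\bS=\nabla_\Gamma\bn\) be the shape operator and \(\kappa\) its largest eigenvalue, so that \(\kappa=1\) when \(D\) is the unit ball. We assume
\begin{equation}\label{eq:friction}
 \alpha\in W^{1,\infty}(\Gamma),\qquad \alpha\ge2\max\{\kappa,0\}\quad\text{on }\Gamma,
\end{equation}
and take data
\begin{equation}\label{eq:data}
 \ff\in L^2(D),\qquad a\in H^{3/2}(\Gamma)\cap L^\infty(\Gamma),\qquad
 \bg\in H^{1/2}(\Gamma),\quad\bg\cdot\bn=0.
\end{equation}
Write \(\mathcal V\) for the divergence-free fields in \(C_c^\infty(\overline D;\R^d)\) that are tangent to \(\Gamma\). A \emph{weak solution} is a divergence-free field \(\bu\in H^1_{\rm loc}(\overline D)\) with \(\bu\cdot\bn=a\) such that
\begin{equation}\label{eq:weak}
 2\int_D\bE_{\bu}:\bE_{\bp}+\int_D((\bu\cdot\nabla)\bu)\cdot\bp
 +\int_\Gamma(\alpha\bu_\tau-\bg)\cdot\bp=\int_D\ff\cdot\bp
 \qquad(\bp\in\mathcal V).
\end{equation}

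\begin{theorem}\label{thm:main}
Let \(D\subset\R^d\), \(d\ge2\), be a smooth bounded domain, and assume \eqref{eq:flux}--\eqref{eq:data}.
\begin{enumerate}
\item[\textup{(i)}] Problem \eqref{eq:NS}--\eqref{eq:BC} has a weak solution satisfying
\begin{equation}\label{eq:mainbound}
 \|\bu\|_{H^1(D)}\le C\,e^{C_D\|a\|_{L^\infty(\Gamma)}}
 \bigl(\|a\|_{H^{3/2}(\Gamma)}+\|\bg\|_{H^{1/2}(\Gamma)}+\|\ff\|_{L^2(D)}\bigr),
\end{equation}
where \(C_D\) depends only on \(D\), and \(C\) only on \(D\) and \(\alpha\).
\item[\textup{(ii)}] Every weak solution that belongs to \(W^{1,q}(D)\) for some \(q>d\) satisfies \eqref{eq:mainbound}.
\end{enumerate}
\end{theorem}

In an exterior domain no flux condition is needed.

\begin{theorem}\label{thm:exterior}
Let \(D\subset\R^d\), \(d\ge3\), be a smooth exterior domain. Assume \eqref{eq:friction}, \eqref{eq:data}, and \(\ff\in L^{2d/(d+2)}(D)\). Then \eqref{eq:NS}--\eqref{eq:BC} has a weak solution with
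\[
 \nabla\bu\in L^2(D),\qquad \bu\in L^{2d/(d-2)}(D).
\]
\end{theorem}

\begin{remark}\label{rem:main}
(1) Condition \eqref{eq:friction} does not involve the data. A general viscosity \(\nu\) is reduced to \(\nu=1\) by dividing \(\bu\) by \(\nu\). The condition then says that the slip length \(\nu/\alpha\) is at most \(1/(2\kappa)\) wherever \(\kappa>0\). Thus, in a given domain, every sufficiently small positive slip length is admissible at all Reynolds numbers. Outside a finite union of disjoint convex bodies, every Lipschitz \(\alpha\ge0\) is admissible, including perfect slip.

(2) For \(d=3\), the \(L^s\) regularity theory of the Stokes system \cite{AR,AACG}, applied with \(s=3/2\) and then \(s=2\), puts every weak solution in a bounded domain into \(H^2\subset W^{1,6}\). Hence \eqref{eq:mainbound} holds for all weak solutions, and these are smooth when \(\alpha\) and the data are smooth.

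(3) The bound in Theorem~\ref{thm:main}(ii) is false if the factor \(2\) in \eqref{eq:friction} is replaced by any smaller nonnegative number, and its exponential growth in \(a\) cannot be avoided. It can also fail in the unit ball of \(\R^3\) when \(\alpha\) is arbitrarily close to \(2\) outside two arbitrarily small caps. See Appendix~\ref{app:examples}.

(4) Our constant \(C\) is not uniform as \(\alpha\to\infty\). We therefore do not solve the three-dimensional problem with the no-slip condition.
\end{remark}

The proof has three ingredients. The first is the scalar equation for the Bernoulli function \(\Phi=p+\frac12|\bu|^2\). Put
\begin{equation}\label{eq:Bh}
 \Omega_{\bu}:=\nabla\bu-(\nabla\bu)^\top,\qquad
 \bB:=\alpha\mathbf I-2\bS,\qquad \bh:=\bg-2\nabla_\Gamma a.
\end{equation}
By \eqref{eq:friction}, \(\bB\) is nonnegative on tangent vectors. A smooth solution satisfies
\begin{equation}\label{eq:bernoulli}
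 \begin{aligned}
 -\Delta\Phi+\bu\cdot\nabla\Phi&=-\tfrac12|\Omega_{\bu}|^2+\ff\cdot\bu-\dv\ff&&\text{in }D,\\
 \partial_{\bn}\Phi&=-(\bB\bu_\tau-\bh)\cdot\bu_\tau+\dv_\Gamma(\bB\bu_\tau-\bh)+\ff\cdot\bn&&\text{on }\Gamma.
 \end{aligned}
\end{equation}
The quadratic terms on the right are nonpositive, and the others are at most linear in \(\bu\). Integration over \(D\), however, leaves the term \(\int_\Gamma a\Phi\), which is quadratic and has no sign. This is the usual obstruction in the flux problem.

The Bernoulli equation is also central to the work of Lai, Zhang, and Zheng \cite{LZZ} on forward self-similar solutions in high dimensions. They absorb a large irrotational drift into the velocity, which leaves the vorticity and the rotational form of the equations unchanged. They then test the Bernoulli equation against a positive supersolution of the adjoint operator, within an approximation designed to retain this structure. We borrow the idea of such an approximation; the potential flow carrying the fluxes resembles their irrotational drift.

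The second ingredient is the choice of weight. In place of an explicit barrier we take the positive solution of
\begin{equation}\label{eq:adjoint}
 \dv(\nabla w+w\bu)=0\quad\text{in }D,\qquad(\nabla w+w\bu)\cdot\bn=0\quad\text{on }\Gamma.
\end{equation}
Multiplication of \eqref{eq:bernoulli} by \(w\) removes \(\Phi\) altogether; equivalently, we test the momentum equation with \(\nabla w+w\bu\). Although \(w\) depends on the unknown velocity, the truncations of \(\log w\) satisfy the same energy identities as those of a harmonic function with Neumann datum \(-a\). Consequently \(\max w/\min w\) and \(\|\nabla\log w\|_2\) are bounded in terms of \(a\) alone.

Duality arguments for the head pressure go back to Frehse and R\r u\v zi\v cka \cite{FR}, and adjoint weights appear in the work of Pineau and Vicol \cite{PV} on backward self-similar solutions. Positive solutions of \eqref{eq:adjoint} were studied by Droniou and V\'azquez \cite{DV}. Bounds independent of a divergence-free drift are known for scalar Dirichlet problems \cite{BKNR}, and the iteration we use is Stampacchia's \cite{Stampacchia}.

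The third ingredient is an approximation in which this test field is admissible in every dimension. The artificial compressibility of \cite{LZZ} gives up \(\dv\bu=0\), which our bounds on \(w\) require. We use instead a power-law regularization in the tradition of Ladyzhenskaya and Lions \cite{Lions}, replacing \(\Omega_{\bu}\) by \((1+\varepsilon|\Omega_{\bu}|^{q-2})\Omega_{\bu}\) in \emph{both} the viscous and the convective term. The cancellation behind \eqref{eq:bernoulli} then survives exactly.

Section~\ref{sec:weight} constructs the weight. Section~\ref{sec:bounded} proves the weighted energy identity and solves the approximate problems. Section~\ref{sec:exterior} derives estimates on expanding domains and concludes the proofs of both theorems. Appendix~\ref{app:tools} lists the classical results we use, and Appendix~\ref{app:examples} contains the examples.

\subsection*{Notation}
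Domains are open and connected. We write \((\nabla\bv)_{ij}=\partial_jv_i\), \((\bu\otimes\bv)_{ij}=u_iv_j\), and \(X:Y=\sum_{i,j}X_{ij}Y_{ij}\), and we sum over repeated indices. The symbol \(\|\cdot\|_s\) denotes the \(L^s\) norm over the set on which the function is defined, \(s'\) is the conjugate exponent, and \(z_+=\max\{z,0\}\). Volume and surface measures are omitted from integrals. For bounded \(D\) and \(q\ge2\), set
\[
 V_q:=\{\bv\in W^{1,q}(D;\R^d)\mid\dv\bv=0,\ \bv\cdot\bn=0\text{ on }\Gamma\}.
\]

\section{The adjoint weight and drift-independent bounds}\label{sec:weight}

Let \(D\) be bounded. Fix \(r>2\) and \(\Lambda>0\) such that
\begin{equation}\label{eq:trace}
 \|z\|_{L^r(\Gamma)}\le\Lambda\|\nabla z\|_{L^2(D)}
 \quad\text{whenever }z\in H^1(D)\text{ and }|\{z=0\}|\ge\tfrac12|D|.
\end{equation}
By the trace and Poincar\'e inequalities, \(r=2d/(d-1)\) is always possible. We keep track of \(\Lambda\) for use in Section~\ref{sec:exterior}.

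\begin{proposition}\label{prop:weight}
Let \(q>d\), let \(\bu\in W^{1,q}(D)\) be divergence-free, and put \(a=\bu\cdot\bn\). There exists \(w\in W^{2,q}(D)\) such that \(\nabla w+w\bu\in V_q\) and
\begin{equation}\label{eq:weightbounds}
 0\le\log w\le c_r\Lambda^2\|a\|_\infty^{2/r}\|a\|_1^{1-2/r},
 \qquad \|\nabla\log w\|_2\le2\Lambda\|a\|_{r'},
\end{equation}
where \(c_r\) depends only on \(r\).
\end{proposition}

\begin{proof}
If \(a=0\), take \(w=1\). Assume from now on that \(a\ne0\).

\smallskip\noindent\emph{Step 1.}
Since \(\bu\) is bounded, the form \((w,\psi)\mapsto\int_D(\nabla w+w\bu)\cdot\nabla\psi\) is a compact perturbation of the inner product of \(H^1(D)\). It therefore defines a Fredholm operator of index zero from \(H^1(D)\) to its dual. Every functional in the range vanishes on constants, so the operator is not onto. Hence there is a nonzero \(w\in H^1(D)\) with
\begin{equation}\label{eq:weakadjoint}
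 \int_D(\nabla w+w\bu)\cdot\nabla\psi=0\qquad(\psi\in H^1(D)).
\end{equation}
After a change of sign we may suppose \(\operatorname{ess\,sup}w>0\).

\smallskip\noindent\emph{Step 2.}
Fix \(\delta>0\) and let \(L:=\log\max\{w,\delta\}\in H^1(D)\). For \(k\in\R\), let \(z\) be either \((L-k)_+\) or \(-(k-L)_+\). In both cases \(z=Z(w)\), where \(Z\) is Lipschitz and \(Z'(s)=s^{-1}\mathbf 1_I(s)\) for an interval \(I\subset(\delta,\infty)\), possibly empty. Define
\[
 \psi:=G(w),\qquad G(s):=\int_{I\cap(-\infty,s)}\sigma^{-2}\,\mathrm d\sigma.
\]
Then \(\psi\in H^1(D)\), and the chain rule gives \(\nabla w\cdot\nabla\psi=|\nabla z|^2\) and \(w\nabla\psi=\nabla z\). By \eqref{eq:weakadjoint} and \(\dv\bu=0\),
\begin{equation}\label{eq:level}
 \int_D|\nabla z|^2=-\int_D\bu\cdot\nabla z=-\int_\Gamma az.
\end{equation}

\smallskip\noindent\emph{Step 3.}
Let \(k_0\) be a median of \(L\) in \(D\), and set
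\[
 K:=\Lambda^2\|a\|_\infty^{2/r},\qquad \mu(k):=\int_{\Gamma\cap\{L>k\}}|a|.
\]
For \(k\ge k_0\), inequality \eqref{eq:trace} applies to \(z=(L-k)_+\). Writing \(Y=(\int_\Gamma|a|z^r)^{1/r}\), we obtain from \eqref{eq:level} and H\"older's inequality
\[
 Y^2\le K\|\nabla z\|_2^2\le KY\mu(k)^{1-1/r}.
\]
It follows that
\[
 (l-k)\,\mu(l)^{1/r}\le K\mu(k)^{1-1/r}\qquad(l>k\ge k_0).
\]
Put
\[
 H:=2^{\frac{r-1}{r-2}}K\|a\|_1^{1-2/r},\qquad
 y_j:=\mu\bigl(k_0+(1-2^{-j})H\bigr)^{1/r}.
\]
Then \(y_0\le\|a\|_1^{1/r}\) and \(y_{j+1}\le2^{j+1}KH^{-1}y_j^{r-1}\). Induction yields \(y_j\le2^{-j/(r-2)}\|a\|_1^{1/r}\), so \(\mu(k_0+H)=0\). By \eqref{eq:level}, the function \((L-k_0-H)_+\) is constant. It vanishes on at least half of \(D\), and thus \(L\le k_0+H\). The same argument with the lower truncations gives \(L\ge k_0-H\).

The essential oscillation of \(L\) is therefore at most \(2H\), for every \(\delta\). In particular \(w\) is bounded above. Choosing \(\delta<e^{-2H}\operatorname{ess\,sup}w\), we find \(L>\log\delta\) almost everywhere. Hence \(w>\delta\) and \(L=\log w\).

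Next, \eqref{eq:level} with \(k=k_0\) and \eqref{eq:trace} give \(\|\nabla z\|_2\le\Lambda\|a\|_{r'}\) for both choices of \(z\). Multiplying \(w\) by a constant so that its essential infimum is \(1\), we obtain both bounds in \eqref{eq:weightbounds}.

\smallskip\noindent\emph{Step 4.}
By \eqref{eq:weakadjoint}, the bounded function \(w\) is a weak solution of
\[
 -\Delta w=\bu\cdot\nabla w\quad\text{in }D,\qquad
 \partial_{\bn}w=-w\bu\cdot\bn\quad\text{on }\Gamma.
\]
If \(w\in W^{1,s}\) with \(2\le s\le q\), then \(\bu\cdot\nabla w\in L^s\) and \(w\bu\in W^{1,s}\). Lemma~\ref{lem:classical}(a) then gives \(w\in W^{2,s}\). Starting from \(s=2\) and using Sobolev's embedding, we reach \(s=q\) in finitely many steps. Thus \(\nabla w+w\bu\in W^{1,q}\), and \eqref{eq:weakadjoint} says that this field is divergence-free and tangent to \(\Gamma\).
\end{proof}

\section{A priori bounds and existence in bounded domains}\label{sec:bounded}

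In this section \(D\) is bounded and \eqref{eq:friction} holds.

\subsection{Rotational formulation and weighted energy identity}

\begin{lemma}\label{lem:green}
For \(\bu\in H^1(D)\) and \(\bp\in V_2\),
\begin{equation}\label{eq:green}
 2\int_D\bE_{\bu}:\bE_{\bp}=\frac12\int_D\Omega_{\bu}:\Omega_{\bp}
 +2\int_\Gamma\bigl(\nabla_\Gamma(\bu\cdot\bn)-\bS\bu_\tau\bigr)\cdot\bp,
\end{equation}
where the boundary integral is the pairing of \(H^{-1/2}(\Gamma)\) with \(H^{1/2}(\Gamma)\). Moreover, there is \(c=c(D,\alpha)>0\) such that, for all \(\bv\in V_2\),
\begin{equation}\label{eq:coercive}
 Q(\bv):=\frac12\|\Omega_{\bv}\|_2^2+\int_\Gamma\bB\bv\cdot\bv
 =2\|\bE_{\bv}\|_2^2+\int_\Gamma\alpha|\bv|^2\ge c\|\bv\|_{H^1}^2.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:green} are continuous in \(\bu\in H^1\), so we may take \(\bu\) smooth. Pointwise,
\[
 2\bE_{\bu}:\bE_{\bp}-\tfrac12\Omega_{\bu}:\Omega_{\bp}=2\,\partial_ju_i\,\partial_i\varphi_j,
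\]
and integration by parts gives
\[
 \int_D\partial_ju_i\,\partial_i\varphi_j=\int_\Gamma\bn\cdot(\bp\cdot\nabla)\bu-\int_D\bp\cdot\nabla\dv\bu.
\]
The last integral vanishes because \(\bp\in V_2\). Since \(\bp\) is tangential and \(\bS\) is symmetric,
\[
 \bn\cdot(\bp\cdot\nabla)\bu=\bp\cdot\nabla_\Gamma(\bu\cdot\bn)-\bS\bu_\tau\cdot\bp.
\]
This proves \eqref{eq:green}, and the choice \(\bu=\bp=\bv\) proves the equality in \eqref{eq:coercive}. At a point of \(\Gamma\) farthest from the origin we have \(\alpha\ge2\kappa>0\). The lower bound therefore follows from Lemma~\ref{lem:classical}(b).
\end{proof}

We have \((\bu\cdot\nabla)\bu=\Omega_{\bu}\bu+\frac12\nabla|\bu|^2\), with \(|\bu|^2\in W^{1,1}\). By \eqref{eq:green} and \eqref{eq:Bh}, the weak formulation \eqref{eq:weak} is equivalent to
\begin{equation}\label{eq:rot}
 \frac12\int_D\Omega_{\bu}:\Omega_{\bp}+\int_D(\Omega_{\bu}\bu)\cdot\bp
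 +\int_\Gamma(\bB\bu_\tau-\bh)\cdot\bp=\int_D\ff\cdot\bp\qquad(\bp\in\mathcal V).
\end{equation}
Until the final proof, \(\bh\) denotes an arbitrary tangential field in \(H^{1/2}(\Gamma)\).

If \(a\in H^{1/2}(\Gamma)\) has integral zero, let \(\bb\) be the gradient of a harmonic function with Neumann datum \(a\). By Lemma~\ref{lem:classical}(a),
\begin{equation}\label{eq:potential}
 \dv\bb=0,\qquad\Omega_{\bb}=0,\qquad\bb\cdot\bn=a,\qquad
 \|\bb\|_{H^1}\le C\|a\|_{H^{1/2}}.
\end{equation}

For \(q>d\) and \(\varepsilon\ge0\), set \(\Sigma_\varepsilon(X):=(1+\varepsilon|X|^{q-2})X\). Given \(0<t\le1\), consider divergence-free fields \(\bu\in W^{1,q}(D)\) with \(\bu\cdot\bn=a\) that satisfy
\begin{equation}\label{eq:approx}
 \frac12\int_D\Sigma_\varepsilon(\Omega_{\bu}):\Omega_{\bp}
 +t\int_D\bigl(\Sigma_\varepsilon(\Omega_{\bu})\bu\bigr)\cdot\bp
 +\int_\Gamma(\bB\bu_\tau-\bh)\cdot\bp=\int_D\ff\cdot\bp
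\end{equation}
for all \(\bp\in V_q\). All integrals converge, since \(\Sigma_\varepsilon(\Omega_{\bu})\in L^{q'}\) and \(\bu\in L^\infty\). The parameter \(t\) will serve for a homotopy. We write
\[
 \mathcal E_\varepsilon(\bu):=\frac12\int_D\bigl(|\Omega_{\bu}|^2+\varepsilon|\Omega_{\bu}|^q\bigr)
 +\int_\Gamma\bB\bu_\tau\cdot\bu_\tau.
\]

\begin{proposition}\label{prop:apriori}
Let \(\bu\) be a solution of \eqref{eq:approx}, and let \(w\) be the weight given by Proposition~\ref{prop:weight} for the field \(t\bu\). Then
\begin{equation}\label{eq:identity}
 \begin{aligned}
 &\frac12\int_Dw\bigl(|\Omega_{\bu}|^2+\varepsilon|\Omega_{\bu}|^q\bigr)
 +\int_\Gamma w\,\bB\bu_\tau\cdot\bu_\tau\\
 &\qquad=\int_D\ff\cdot\Bigl(\frac{\nabla w}{t}+w\bu\Bigr)
 +\int_\Gamma w\,\bh\cdot\bu_\tau
 -\int_\Gamma(\bB\bu_\tau-\bh)\cdot\frac{\nabla_\Gamma w}{t}.
 \end{aligned}
\end{equation}
Moreover, with \(N:=\|a\|_{H^{1/2}}+\|\bh\|_{H^{1/2}}+\|\ff\|_2\),
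\begin{equation}\label{eq:apriori}
 \|\bu\|_{H^1}^2+\varepsilon\|\Omega_{\bu}\|_q^q\le Ce^{2C_D\|a\|_\infty}N^2.
\end{equation}
Here \(C_D\) depends only on \(D\), and \(C\) only on \(D\) and \(\alpha\).
\end{proposition}

\begin{proof}
\noindent\emph{Step 1.}
The field \(\bJ:=t^{-1}\nabla w+w\bu\) belongs to \(V_q\). The gradient does not contribute to its vorticity, so
\[
 \Omega_{\bJ}=w\Omega_{\bu}+\bu\otimes\nabla w-\nabla w\otimes\bu.
\]
For every antisymmetric matrix \(\Sigma\) we therefore have
\[
 \tfrac12\Sigma:\Omega_{\bJ}=\tfrac12w\,\Sigma:\Omega_{\bu}+\Sigma_{ij}u_i\partial_jw
 =\tfrac12w\,\Sigma:\Omega_{\bu}-(\Sigma\bu)\cdot\nabla w.
\]
Since \((\Sigma\bu)\cdot\bu=0\), also \(t(\Sigma\bu)\cdot\bJ=(\Sigma\bu)\cdot\nabla w\). Adding the two relations gives the pointwise identity
\[
 \tfrac12\Sigma:\Omega_{\bJ}+t(\Sigma\bu)\cdot\bJ=\tfrac12w\,\Sigma:\Omega_{\bu}.
\]
We apply it with \(\Sigma=\Sigma_\varepsilon(\Omega_{\bu})\) and take \(\bp=\bJ\) in \eqref{eq:approx}. As \(\bJ=t^{-1}\nabla_\Gamma w+w\bu_\tau\) on \(\Gamma\), the result is \eqref{eq:identity}.

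\smallskip\noindent\emph{Step 2.}
Use \eqref{eq:weightbounds} with \(r=2d/(d-1)\) and normal trace \(ta\). For a suitable \(C_D\), and with \(M:=e^{C_D\|a\|_\infty}\),
\[
 1\le w\le M,\qquad t^{-1}\|\nabla w\|_2\le2\Lambda M\|a\|_{r'}\le CMN.
\]
Both integrands on the left of \eqref{eq:identity} are nonnegative, so that side is at least \(\mathcal E_\varepsilon(\bu)\). Multiplication by the Lipschitz matrix \(\bB\) is bounded on \(H^{1/2}(\Gamma)\). Lemma~\ref{lem:classical}(d) and the trace theorem thus yield
\[
 \biggl|\int_\Gamma(\bB\bu_\tau-\bh)\cdot\frac{\nabla_\Gamma w}{t}\biggr|
 \le CMN\bigl(\|\bu\|_{H^1}+N\bigr).
\]
The other two terms on the right of \eqref{eq:identity} obey the same bound by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:Eupper}
 \mathcal E_\varepsilon(\bu)\le CMN\bigl(\|\bu\|_{H^1}+N\bigr).
\end{equation}
On the other hand, \(\bu-\bb\in V_2\), and \eqref{eq:coercive}, \eqref{eq:potential}, and \(\bB\ge0\) imply
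\[
 \|\bu\|_{H^1}^2\le C\bigl(Q(\bu-\bb)+N^2\bigr)\le C\bigl(\mathcal E_\varepsilon(\bu)+N^2\bigr).
\]
Together with \eqref{eq:Eupper}, this gives \(\|\bu\|_{H^1}\le CMN\). Substitution into \eqref{eq:Eupper} bounds the remaining term in \eqref{eq:apriori}.
\end{proof}

\subsection{Rotational power-law approximation}

We now fix \(q=d+1\).

\begin{proposition}\label{prop:approx}
Let \(a\in C^\infty(\Gamma)\) have integral zero, let \(\ff\in L^2(D)\), and let \(\bh\in H^{1/2}(\Gamma)\) be tangential.
\begin{enumerate}
\item[\textup{(i)}] For every \(\varepsilon\in(0,1]\), problem \eqref{eq:approx} with \(t=1\) has a solution \(\bu_\varepsilon\).
\item[\textup{(ii)}] Along a sequence \(\varepsilon\downarrow0\), these solutions converge weakly in \(H^1(D)\) to a divergence-free field \(\bu\) satisfying \(\bu\cdot\bn=a\) and \eqref{eq:rot}.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1.}
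The field \(\bb\) in \eqref{eq:potential} is smooth on \(\overline D\). Define \(\mathcal A,\mathcal N:V_q\to V_q^*\) by
\begin{align*}
 \langle\mathcal A\bv,\bp\rangle&:=\frac12\int_D\Sigma_\varepsilon(\Omega_{\bv}):\Omega_{\bp}+\int_\Gamma\bB\bv\cdot\bp,\\
 \langle\mathcal N\bv,\bp\rangle&:=\int_D\bigl[\ff-\Sigma_\varepsilon(\Omega_{\bv})(\bb+\bv)\bigr]\cdot\bp
 +\int_\Gamma(\bh-\bB\bb_\tau)\cdot\bp.
\end{align*}
The operator \(\mathcal A\) is continuous and bounded on bounded sets, and \(\mathcal A0=0\). Recall that
\[
 (|X|^{q-2}X-|Y|^{q-2}Y):(X-Y)\ge2^{2-q}|X-Y|^q.
\]
Writing \(\bv=\bv_1-\bv_2\), we deduce from \eqref{eq:coercive} and Lemma~\ref{lem:classical}(c) that
\[
 \langle\mathcal A\bv_1-\mathcal A\bv_2,\bv\rangle
 \ge Q(\bv)+2^{1-q}\varepsilon\|\Omega_{\bv}\|_q^q
 \ge c_\varepsilon\min\bigl\{\|\bv\|_{W^{1,q}}^2,\|\bv\|_{W^{1,q}}^q\bigr\}.
\]
By Lemma~\ref{lem:fixed}(a), \(\mathcal A\) is onto. The same inequality shows that it is injective and that its inverse is continuous.

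The map \(\bv\mapsto\Sigma_\varepsilon(\Omega_{\bv})(\bb+\bv)\) is continuous from \(V_q\) to \(L^{q'}\) and bounded on bounded sets. The natural map \(L^{q'}\to V_q^*\) is compact, being the adjoint of a compact embedding. Therefore
\[
 T(\bv,t):=\mathcal A^{-1}(t\,\mathcal N\bv)
\]
is a continuous compact map from \(V_q\times[0,1]\) to \(V_q\), with \(T(\cdot,0)=0\).

Suppose \(\bv=T(\bv,t)\) with \(t>0\). Since \(\Omega_{\bb}=0\), the field \(\bu=\bb+\bv\) solves \eqref{eq:approx} with \(\ff\) and \(\bh\) replaced by
\[
 t\ff\qquad\text{and}\qquad t\bh+(1-t)\bB\bb_\tau.
\]
These data are bounded uniformly in \(t\). By \eqref{eq:apriori} and Lemma~\ref{lem:classical}(c), so is \(\|\bv\|_{W^{1,q}}\). Lemma~\ref{lem:fixed}(b) provides a fixed point at \(t=1\), proving (i).

\smallskip\noindent\emph{Step 2.}
By \eqref{eq:apriori}, both \(\|\bu_\varepsilon\|_{H^1}\) and \(\varepsilon\|\Omega_{\bu_\varepsilon}\|_q^q\) are bounded. Lemma~\ref{lem:classical}(c), applied to \(\bu_\varepsilon-\bb\), shows that \(\varepsilon^{1/q}\bu_\varepsilon\) is bounded in \(W^{1,q}\). It tends to zero in \(L^2\), and hence, by compactness, in \(L^q\). It follows that
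\[
 \varepsilon\int_D|\Omega_{\bu_\varepsilon}|^{q-1}(1+|\bu_\varepsilon|)
 \le\bigl(\varepsilon\|\Omega_{\bu_\varepsilon}\|_q^q\bigr)^{1/q'}
 \varepsilon^{1/q}\bigl\|1+|\bu_\varepsilon|\bigr\|_q\longrightarrow0.
\]
Thus both regularizing terms in \eqref{eq:approx} vanish in the limit for each \(\bp\in\mathcal V\).

Along a subsequence, \(\bu_\varepsilon\to\bu\) weakly in \(H^1(D)\) and strongly in \(L^2(D)\) and \(L^2(\Gamma)\). In particular, \(\Omega_{\bu_\varepsilon}\bu_\varepsilon\to\Omega_{\bu}\bu\) weakly in \(L^1(D)\). The remaining terms and the two constraints are linear, and (ii) follows.
\end{proof}

\section{Exterior domains and conclusion}\label{sec:exterior}

\subsection{Uniform estimates on expanding domains}

Let \(D\subset\R^d\), \(d\ge3\), be an exterior domain, and write \(2^*=2d/(d-2)\). After a translation we may assume \(0\notin\overline D\). Let \(B_R\) be the ball of radius \(R\) about the origin, and choose \(R_0\ge1\) with \(\R^d\setminus D\subset B_{R_0/2}\). For \(R\ge R_0\), set \(D_R:=D\cap B_R\). This is a smooth bounded domain with boundary \(\Gamma\cup\partial B_R\).

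\begin{lemma}\label{lem:uniform}
Inequality \eqref{eq:trace} holds for \(D_R\) with \(r=2(d-1)/(d-2)\) and a constant \(\Lambda\) independent of \(R\). Also, with \(C\) independent of \(R\),
\begin{equation}\label{eq:uniformKorn}
 \|\nabla\bv\|_2^2+\|\bv\|_{2^*}^2
 \le C\Bigl(\|\bE_{\bv}\|_2^2+\frac1R\int_{\partial B_R}|\bv|^2\Bigr)
 \qquad(\bv\in H^1(D_R)).
\end{equation}
\end{lemma}

\begin{proof}
Let \(z\in H^1(D_R)\) vanish on at least half of \(D_R\). Subtract its mean over \(D_{R_0}\), extend from \(D_{R_0}\) to \(B_{R_0}\), and add the mean back. This produces an extension \(\tilde z\in H^1(B_R)\) with \(\|\nabla\tilde z\|_2\le C\|\nabla z\|_2\), which vanishes on at least a quarter of \(B_R\). The Sobolev--Poincar\'e and trace inequalities on the ball are scale-invariant for our exponents, and give
\[
 \|\tilde z\|_{L^{2^*}(B_R)}+\|z\|_{L^r(\partial B_R)}\le C\|\nabla z\|_2.
\]
The trace inequality on \(D_{R_0}\) then controls \(\|z\|_{L^r(\Gamma)}\).

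For \eqref{eq:uniformKorn}, repeat the extension, subtracting instead the rigid motion supplied by Lemma~\ref{lem:classical}(b) on \(D_{R_0}\). We obtain \(\tilde\bv\in H^1(B_R)\) with \(\|\bE_{\tilde\bv}\|_2\le C\|\bE_{\bv}\|_2\). On the unit ball, \eqref{eq:uniformKorn} follows from Lemma~\ref{lem:classical}(b) and Sobolev's inequality. All its terms scale alike, so it holds on \(B_R\) with the same constant. We apply it to \(\tilde\bv\).
\end{proof}

Given \(a\in C^\infty(\Gamma)\), put \(F=\int_\Gamma a\) and extend the data to \(\partial B_R\) by
\begin{equation}\label{eq:outer}
 a=-\frac{F}{|\partial B_R|},\qquad\alpha=\frac2R,\qquad\bh=0.
\end{equation}
Then \eqref{eq:flux} and \eqref{eq:friction} hold for \(D_R\), and \(\bB=0\) on \(\partial B_R\).

\begin{proposition}\label{prop:exterior}
Assume \eqref{eq:friction} on \(\Gamma\) and \(\ff\in L^2(D)\cap L^{2d/(d+2)}(D)\). Every solution \(\bu\) of \eqref{eq:approx} on \(D_R\), with \(t=1\) and the data extended by \eqref{eq:outer}, satisfies
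\begin{equation}\label{eq:exteriorbound}
 \|\nabla\bu\|_{L^2(D_R)}+\|\bu\|_{L^{2^*}(D_R)}\le C.
\end{equation}
The constant depends on \(D\), \(\alpha|_\Gamma\), \(\ff\), \(\bh\), and an upper bound for \(\|a\|_{H^{1/2}(\Gamma)}+\|a\|_{L^\infty(\Gamma)}\), but not on \(R\) or \(\varepsilon\).
\end{proposition}

\begin{proof}
Denote the left side of \eqref{eq:exteriorbound} by \(X\). The extended datum \(a\) is bounded in \(L^1(\partial D_R)\) and \(L^\infty(\partial D_R)\), uniformly in \(R\). Proposition~\ref{prop:weight} and Lemma~\ref{lem:uniform} therefore give a weight with
\[
 1\le w\le C,\qquad\|\nabla w\|_{L^2(D_R)}\le C.
\]
In \eqref{eq:identity} all integrals over \(\partial B_R\) vanish. Those over \(\Gamma\) on the right side are estimated by the trace theorem and Lemma~\ref{lem:classical}(d) on the fixed domain \(D_{R_0}\). The force term is at most
\[
 \|\ff\|_2\|\nabla w\|_2+C\|\ff\|_{2d/(d+2)}\|\bu\|_{2^*}.
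\]
Consequently,
\begin{equation}\label{eq:Eexterior}
 \mathcal E_\varepsilon(\bu)\le C(1+X).
\end{equation}

For the lower bound, let \(\mathbf s(\bx):=-F\bx/(|\partial B_1||\bx|^d)\). This field is divergence-free in \(D\), and \(\int_\Gamma\mathbf s\cdot\bn=F\). By Lemma~\ref{lem:classical}(e), there is a divergence-free \(\mathbf c\in H^1(D_{R_0})\) with trace \((a-\mathbf s\cdot\bn)\bn\) on \(\Gamma\) and trace zero on \(\partial B_{R_0}\). Extend it by zero. The field \(\mathbf s+\mathbf c\) has the same normal trace as \(\bu\) on \(\partial D_R\), and
\[
 \|\nabla(\mathbf s+\mathbf c)\|_{L^2(D)}+\|\mathbf s+\mathbf c\|_{L^{2^*}(D)}\le C.
\]
Apply \eqref{eq:uniformKorn} and the equality in \eqref{eq:coercive}, both on \(D_R\), to \(\bv=\bu-\mathbf s-\mathbf c\). Since \(\alpha\ge0\) on \(\Gamma\) and \(\alpha=2/R\) on \(\partial B_R\), we get
\[
 X^2\le C\bigl(1+Q(\bv)\bigr)\le C\bigl(1+\mathcal E_\varepsilon(\bu)\bigr).
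\]
With \eqref{eq:Eexterior}, this bounds \(X\).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exterior}]
In both cases fix \(\bh=\bg-2\nabla_\Gamma a\in H^{1/2}(\Gamma)\). Smooth \(a\) by the heat semigroup of \(\Gamma\), setting \(a_j:=e^{\Delta_\Gamma/j}a\). Then
\[
 \int_\Gamma a_j=\int_\Gamma a,\qquad\|a_j\|_\infty\le\|a\|_\infty,\qquad
 a_j\to a\quad\text{in }H^{3/2}(\Gamma).
\]

Suppose first that \(D\) is bounded. Proposition~\ref{prop:approx} provides divergence-free solutions \(\bu_j\) of \eqref{eq:rot} with \(\bu_j\cdot\bn=a_j\). By \eqref{eq:apriori} and weak lower semicontinuity,
\[
 \|\bu_j\|_{H^1}\le Ce^{C_D\|a\|_\infty}
 \bigl(\|a_j\|_{H^{1/2}}+\|\bh\|_{H^{1/2}}+\|\ff\|_2\bigr).
\]
A subsequence converges weakly in \(H^1(D)\) and strongly in \(L^2(D)\) and \(L^2(\Gamma)\). Its limit is divergence-free, has normal trace \(a\), and satisfies \eqref{eq:rot} and \eqref{eq:mainbound}. Since \eqref{eq:rot} is equivalent to \eqref{eq:weak}, this proves Theorem~\ref{thm:main}(i).

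For part (ii), observe that \(\mathcal V\) is dense in \(V_q\) for every finite \(q\ge2\). Indeed, approximate \(\bp\in V_q\) in \(W^{1,q}\) by smooth fields \(\bp_j\), and solve
\[
 \Delta\psi_j=\dv\bp_j\quad\text{in }D,\qquad
 \partial_{\bn}\psi_j=\bp_j\cdot\bn\quad\text{on }\Gamma.
\]
Then \(\bp_j-\nabla\psi_j\in\mathcal V\), and \(\nabla\psi_j\to0\) in \(W^{1,q}\) by Lemma~\ref{lem:classical}(a). A weak solution in \(W^{1,q}\), \(d<q<\infty\), thus satisfies \eqref{eq:approx} with \(\varepsilon=0\) and \(t=1\). Estimate \eqref{eq:apriori} gives \eqref{eq:mainbound}.

Finally, let \(D\) be exterior, and take radii \(R_j\to\infty\). Apply Proposition~\ref{prop:approx} on \(D_{R_j}\), with \(a_j\), \(\alpha\), and \(\bh\) extended by \eqref{eq:outer}. By Proposition~\ref{prop:exterior}, the resulting solutions \(\bu_j\) of \eqref{eq:rot} satisfy \eqref{eq:exteriorbound} uniformly in \(j\). A diagonal subsequence converges weakly in \(H^1(D_R)\) and strongly in \(L^2(D_R)\) for every \(R\). The limit \(\bu\) is divergence-free, has normal trace \(a\) on \(\Gamma\), and satisfies \(\nabla\bu\in L^2(D)\) and \(\bu\in L^{2^*}(D)\). Each \(\bp\in\mathcal V\) is an admissible test field for all large \(j\), so \eqref{eq:rot} holds in \(D\). Applying \eqref{eq:green} on \(D_R\), with \(\operatorname{supp}\bp\subset B_R\), converts it into \eqref{eq:weak}.
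\end{proof}

\appendix

\section{Classical inequalities and fixed-point theorems}\label{app:tools}

\begin{lemma}\label{lem:classical}
Let \(D\subset\R^d\) be a smooth bounded domain with boundary \(\Gamma\).
\begin{enumerate}
\item[\textup{(a)}] Let \(2\le s<\infty\), \(f\in L^s(D)\), and \(g\in W^{1-1/s,s}(\Gamma)\), with \(\int_Df+\int_\Gamma g=0\). The problem \(-\Delta z=f\), \(\partial_{\bn}z=g\) has a weak solution in \(H^1(D)\), unique up to a constant. It satisfies
\[
 \|\nabla z\|_{W^{1,s}}\le C\bigl(\|f\|_s+\|g\|_{W^{1-1/s,s}}\bigr)
\]
and is smooth on \(\overline D\) if the data are smooth.
\item[\textup{(b)}] For every \(\bv\in H^1(D;\R^d)\) there is an infinitesimal rigid motion \(\boldsymbol\varrho\) with \(\|\bv-\boldsymbol\varrho\|_{H^1}\le C\|\bE_{\bv}\|_2\). If \(\beta\in C(\Gamma)\) is nonnegative and not identically zero, then
\[
 \|\bv\|_{H^1}^2\le C_\beta\Bigl(\|\bE_{\bv}\|_2^2+\int_\Gamma\beta|\bv|^2\Bigr).
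\]
\item[\textup{(c)}] If \(2\le q<\infty\) and \(\bv\in V_q\), then \(\|\bv\|_{W^{1,q}}\le C(\|\Omega_{\bv}\|_q+\|\bv\|_2)\).
\item[\textup{(d)}] If \(\boldsymbol\xi\in H^{1/2}(\Gamma)\) is tangential and \(z\in H^2(D)\), then
\[
 \biggl|\int_\Gamma\boldsymbol\xi\cdot\nabla_\Gamma z\biggr|
 \le C\|\boldsymbol\xi\|_{H^{1/2}(\Gamma)}\|\nabla z\|_{L^2(D)}.
\]
\item[\textup{(e)}] Every \(\boldsymbol\xi\in H^{1/2}(\Gamma;\R^d)\) with \(\int_\Gamma\boldsymbol\xi\cdot\bn=0\) is the trace of a divergence-free field whose \(H^1\) norm is at most \(C\|\boldsymbol\xi\|_{H^{1/2}}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the \(L^s\) theory of the Neumann problem \cite[Chapter~2]{Grisvard}. The first statement in (b) is Korn's inequality \cite{OSY}. The second follows because \(\int_\Gamma\beta|\boldsymbol\varrho|^2\) is positive definite on rigid motions: the zero set of a nonzero rigid motion is empty or has codimension at least two. Part (c) is the \(L^q\) Gaffney inequality \cite{ISS}, with the lower-order norm weakened from \(L^q\) to \(L^2\) by compactness. Part (d) follows from the boundedness of \(\nabla_\Gamma:H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma)\), the trace theorem, and Poincar\'e's inequality. For (e), see \cite[Section~III.3]{Galdi}.
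\end{proof}

The next two statements are the Browder--Minty theorem \cite[Chapter~2]{Lions} and the Leray--Schauder theorem \cite[Theorem~11.6]{GT}.

\begin{lemma}\label{lem:fixed}
Let \(X\) be a separable reflexive Banach space.
\begin{enumerate}
\item[\textup{(a)}] If \(\mathcal A:X\to X^*\) is continuous, monotone, and bounded on bounded sets, and \(\langle\mathcal Av,v\rangle/\|v\|\to\infty\) as \(\|v\|\to\infty\), then \(\mathcal A\) is onto.
\item[\textup{(b)}] Let \(T:X\times[0,1]\to X\) be continuous and compact, with \(T(\cdot,0)=0\). If the solutions of \(v=T(v,t)\), \(0\le t\le1\), form a bounded set, then \(T(\cdot,1)\) has a fixed point.
\end{enumerate}
\end{lemma}

\section{Explicit flows and sharpness of the a priori bound}\label{app:examples}

The examples below use the spiral flows of Hamel \cite{Hamel} and the vortex of Burgers \cite{Burgers}. The latter is also what the straining lift of \cite{LZZ} produces from the plane Oseen vortex. In both domains \(\max_\Gamma\kappa=1\).

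\begin{proposition}\label{prop:sharp}
Let \(\ff=0\).
\begin{enumerate}
\item[\textup{(i)}] In \(D=\{\frac12<|\bx|<1\}\subset\R^2\), for every constant \(\alpha\in[0,2)\) there are smooth data for which the smooth solutions of \eqref{eq:NS}--\eqref{eq:BC} contain an affine line.
\item[\textup{(ii)}] In the same domain with \(\alpha=2\), for every \(k\ge2\) there is a smooth solution with \(\|a\|_{H^{3/2}}+\|\bg\|_{H^{1/2}}\le Ck\) and \(\|\nabla\bu\|_2\ge c\,2^k/\sqrt k\).
\item[\textup{(iii)}] In the unit ball of \(\R^3\), let
\[
 \alpha_\gamma:=2-\frac{2s}{e^s-1},\qquad s:=\frac\gamma4(x_1^2+x_2^2),\qquad\gamma>0.
\]
Then \(\alpha_\gamma\) is smooth, \(0\le\alpha_\gamma<2\), and \(\alpha_\gamma\to2\) locally uniformly away from the poles as \(\gamma\to\infty\). For each \(\gamma\) there are smooth data for which the smooth solutions with friction \(\alpha_\gamma\) contain an affine line.
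\end{enumerate}
\end{proposition}

\begin{proof}
Let \((\rho,\phi)\) be polar coordinates in the \((x_1,x_2)\)-plane. The swirl \(\mathbf z=\rho^{-1}m(\rho)\be_\phi\) has scalar vorticity \(\omega=m'/\rho\), and
\begin{equation}\label{eq:swirl}
 2\bE_{\mathbf z}=\Bigl(\frac{m'}\rho-\frac{2m}{\rho^2}\Bigr)
 (\be_\rho\otimes\be_\phi+\be_\phi\otimes\be_\rho).
\end{equation}
Take \(\bu=\bb+\mathbf z\), where \(\bb\) is the potential flow \(-k\rho^{-1}\be_\rho\) in the annulus, or \(\gamma(-\frac12x_1,-\frac12x_2,x_3)\) in the ball. Then
\[
 -\Delta\bu+\Omega_{\bu}\bu=(b_\rho\omega-\omega')\be_\phi-\rho^{-1}m\omega\,\be_\rho.
\]
The last term is a gradient. Hence \(\bu\) solves \eqref{eq:NS} whenever \(\omega'=b_\rho\omega\), a condition that is linear in \(\mathbf z\).

In the annulus this condition means \(m'=\mathrm{const}\cdot\rho^{1-k}\). The normal trace is \(-k\) on the outer circle and \(2k\) on the inner one. Let \(\bg=g_0\be_\phi\) on the outer circle and \(\bg=0\) on the inner one. By \eqref{eq:swirl}, the friction law becomes
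\[
 m'(1)=(2-\alpha)m(1)+g_0,\qquad m'(\tfrac12)=(4+\alpha)m(\tfrac12).
\]
For (i), take \(g_0=0\), \(m(\frac12)=1\), and \(m'=(4+\alpha)(2\rho)^{1-k}\). The inner condition holds. The ratio \(m'(1)/m(1)\) is continuous in \(k\), equals \(8(4+\alpha)/(16+3\alpha)\ge2\) at \(k=0\), and tends to zero as \(k\to\infty\). It therefore equals \(2-\alpha\) for some \(k\ge0\). For this \(k\), all the fields \(\bb+\lambda\mathbf z\), \(\lambda\in\R\), solve the same problem.

For (ii), take \(g_0=1\), \(m'=\rho^{1-k}\), and \(m(\frac12)=2^{k-1}/6\). Both boundary conditions hold, and
\[
 \|\omega\|_2^2=\frac{\pi(4^{k-1}-1)}{k-1}.
\]

In the ball, \(m=1-e^{-\gamma\rho^2/4}\) satisfies \(\omega'=b_\rho\omega\) and defines a smooth field \(\mathbf z\) tangent to the sphere. Since \(\bn\cdot\be_\rho=\rho\) there, \eqref{eq:swirl} shows that \(2\bE_{\mathbf z}\bn+\alpha\mathbf z=0\) for \(\alpha=2-\rho m'/m=\alpha_\gamma\). Thus every \(\bb+\lambda\mathbf z\) solves \eqref{eq:NS}--\eqref{eq:BC} with the boundary data of \(\bb\). The stated properties of \(\alpha_\gamma\) follow from its formula.
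\end{proof}

\end{document}
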